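\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Olo}{\mathcal{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\y}{\mathfrak{y}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title[Interpolation on subvarieties]{Interpolation on subvarieties by holomorphic automorphisms of $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the holomorphic automorphism group of $\C^n$, $n>1$, has the parametric Oka property with approximation and with interpolation on arbitrary subvarieties. This solves a problem of Forstneri\v c and L\'arusson. It follows from an Anders\'en--Lempert theorem with exact interpolation on noncompact, possibly nonreduced subspaces. We also show that every isomorphism between smooth $k$-dimensional algebraic subvarieties of $\C^n$ extends to a holomorphic automorphism when $n\ge 3k/2+1$; the known bound was $n\ge 2k+1$. Finally, we give a counterexample to Ugolini's generalized Vaserstein problem.
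\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For $n>1$, Anders\'en--Lempert theory \cite{AL,FR} supplies holomorphic automorphisms of $\C^n$ whose behaviour on a compact set is prescribed up to a small error; see \cite[Chapter 4]{Book}. Much less is known about prescribing an automorphism exactly, and most results concern discrete sets. Rosay and Rudin \cite{RR} prescribed values on tame sequences, and jets were treated in \cite{F99,BF,Var00}. Ugolini \cite{Ugo} allowed the jets along a tame sequence to depend holomorphically on a Stein parameter, provided that their linear parts are nullhomotopic. For finitely many points in Stein manifolds with the density property, see \cite{KRP,RPU}.

One may instead prescribe a whole automorphism at some values of the parameter. Forstneri\v c and L\'arusson \cite{FL} proved that $\Aut(\C^n)$ has the parametric Oka property with approximation and with interpolation on \emph{discrete} sets. They singled out interpolation on arbitrary subvarieties as a challenging problem. Our first main result solves it.

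\begin{theorem}\label{oka}
Let $n>1$, and let $\mathcal G$ be $\Aut(\C^n)$, its volume preserving subgroup or, for even $n$, its symplectic subgroup. Let $X$ be a reduced Stein space, $X_0\subset X$ a closed subvariety and $T\subset X$ a compact $\Olo(X)$-convex set. Let $\Lambda$ be a compact metric space and $\Lambda_0\subset\Lambda$ a closed neighborhood retract. Suppose that $f\colon\Lambda\times X\to\mathcal G$ is continuous, that every $f_\lambda$ is holomorphic on $X_0$ and on a fixed neighborhood of $T$, and that $f_\lambda$ is holomorphic on $X$ for $\lambda\in\Lambda_0$.

Then there is a homotopy $f^s$, $s\in[0,1]$, of maps with the same properties, with $f^0=f$, such that
\begin{itemize}
\item[\rm(i)] $f^s=f$ on $(\Lambda\times X_0)\cup(\Lambda_0\times X)$;
\item[\rm(ii)] $f^s$ is as close to $f$ as desired on $\Lambda\times T$;
\item[\rm(iii)] $f^1_\lambda$ is holomorphic on $X$ for every $\lambda\in\Lambda$.
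\end{itemize}
In particular, a holomorphic map $X_0\to\Aut(\C^n)$ extends holomorphically to $X$ if and only if its linear part at the origin, $X_0\to GL_n(\C)$, extends continuously to $X$.
\end{theorem}

Here $\mathcal G$ carries the compact-open topology, and a map $X\to\mathcal G$ is holomorphic if the associated map $X\times\C^n\to\C^n$ is.

Theorem \ref{oka} comes from a general principle: in Anders\'en--Lempert theory, approximation implies interpolation. An \emph{entire isotopy} of a complex space is a family of automorphisms $\psi_t$, holomorphic in $t\in\C$, with $\psi_0=\Id$. Precise definitions are in Section \ref{sec:main}.

\begin{theorem}\label{exact}
Let $Y$ be a Stein manifold and $\Sigma\subset Y$ a closed complex subspace, not necessarily reduced. Let $\g$ be a closed Lie algebra of holomorphic vector fields tangent to $\Sigma$. Assume that $\g$ has the density property and that the space of restrictions $\g|_\Sigma$ is closed. Let $V_t\in\g$ be holomorphic in $t\in\C$, and suppose that $V_t|_\Sigma$ generates an entire isotopy $\psi_t$ of $\Sigma$. Then the flow of $V_t$ is a limit, locally uniformly on its domain, of entire isotopies of $Y$ which are equal to $\psi_t$ on $\Sigma$.
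\end{theorem}

The relative Anders\'en--Lempert theorems of \cite{KKcrit,KLL} give exact control on a subvariety when the isotopy is the identity there. In Theorem \ref{exact} the isotopy is nontrivial on $\Sigma$, and it need not be a finite composition of flows. The simplest nonreduced case identifies the tangent vectors to the automorphism group.

\begin{corollary}\label{tangent}
Let $\xi$ be a holomorphic vector field on a Stein manifold $Y$ with the density property. There is a holomorphic map $F\colon\C\to\Aut(Y)$ with $F_0=\Id$ and $\partial F_x/\partial x|_{x=0}=\xi$.
\end{corollary}

Our second main result replaces the discrete sets in the jet interpolation theorems by algebraic submanifolds.

\begin{theorem}\label{extend}
Let $Z,Z'\subset\C^n$, $n>1$, be smooth closed algebraic subvarieties of pure dimension $k$, where
\[
 n\ge \tfrac32k+1 .
\]
Then every algebraic isomorphism $\varphi\colon Z\to Z'$ extends to a holomorphic automorphism of $\C^n$.

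Moreover, let $m\ge1$ and let $P\colon\C^n\to\C^n$ be a holomorphic extension of $\varphi$ whose Jacobian matrix $P'$ is invertible along $Z$. There is an automorphism with the same $m$-jet as $P$ at every point of $Z$ if and only if $P'|_Z\colon Z\to GL_n(\C)$ is nullhomotopic.
\end{theorem}

For $n\ge2k+2$ even an algebraic extension of $\varphi$ exists, by the theorem of Kaliman, Nori and Srinivas \cite{Kal91,Sri}. Holomorphic extensions were obtained for $n=2k+1$ by Kaliman \cite{Kal15}; see also Feller and Stampfli \cite{FS}. Jets along curves were studied by Kaliman and Udumyan \cite{KU}. The first new case of the extension statement is that of surfaces in $\C^4$. The factor $3/2$ is the one in the embedding theorem of Eliashberg, Gromov and Sch\"urmann \cite{EG,Sch}, and we shall see that it cannot be lowered below $4/3$.

If the submanifold is not moved, codimension two is enough and parameters are allowed. This is an analogue of Ugolini's theorem in positive dimension.

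\begin{theorem}\label{jets}
Let $Z\subset\C^n$ be a smooth closed algebraic subvariety of codimension at least two, $X$ a reduced Stein space and $m\ge1$. Let $P\colon X\times\C^n\to\C^n$ be holomorphic, with $P_x|_Z=\Id$ and $P_x'$ invertible along $Z$. The following are equivalent.
\begin{itemize}
\item[\rm(a)] There is a holomorphic map $F\colon X\to\Aut(\C^n)$, homotopic to the identity through families fixing $Z$ pointwise, such that $F_x$ and $P_x$ have the same $m$-jet along $Z$ for all $x$.
\item[\rm(b)] The family of automorphisms of the normal bundle of $Z$ induced by $P_x'$ is homotopic to the identity.
\end{itemize}
\end{theorem}

Let us describe the proofs. In Theorem \ref{exact}, an Anders\'en--Lempert approximation of the flow is accurate on a compact part of $\Sigma$ and uncontrolled elsewhere. If one simply keeps correcting the error, the limit need not be surjective. We construct instead two isotopies $g,g'$ with $g=g'\circ\psi$ on $\Sigma$, and we correct them in turn. While one of them is adjusted, the other is frozen on a larger compact set. This is the mechanism behind the open mapping theorem for topological groups \cite{Pettis} and behind Ancel's proof of Effros' theorem \cite{Ancel}. We use it in abstract form (Lemma \ref{effros}). Its hypothesis is verified by applying the linear open mapping theorem to the generators of the isotopies.

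For Theorem \ref{extend} we project $Z$ finitely onto $\C^k$ and view it as a holomorphic family of finite subschemes of $\C^{n-k}$. Lemma \ref{effros} shows that entire deformations of such a family are induced by automorphisms. For families without collisions this is due to Kutzschebauch and Ramos-Peon \cite{KRP}. We then exchange the components of the projection one at a time, as in \cite{Kal91,Kal15}. The deformations and the intermediate embeddings are found by the method of \cite{EG,Sch}, with the following form of Gromov's Oka principle.

\begin{theorem}[Forstneri\v c and Prezelj {\cite[Theorem 1.4]{FP}}]\label{gromov}
Let $\Omega\to B$ be a holomorphic submersion onto a Stein manifold, and let $B_0\subset B$ be a closed subvariety. Suppose that each point of $B\setminus B_0$ has a neighborhood over which finitely many complete holomorphic vector fields, tangent to the fibres, span the tangent spaces of the fibres. Then for every continuous section which is holomorphic near $B_0$ there is a holomorphic section which agrees with it on $B_0$.
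\end{theorem}

Theorems \ref{oka}, \ref{exact} and \ref{jets} are proved in Section \ref{sec:main}, and Theorem \ref{extend} in Section \ref{sec:alg}. All these proofs pass to a limit. Ugolini proposed a different route to parametric interpolation, through finite compositions of flows. In Section \ref{sec:gen} we show that the factorization he asked for does not exist in general.

\section{Main results}\label{sec:main}

Let $X$ be a reduced Stein space, $Y\subset\C^N$ a closed complex submanifold, and $M=X\times Y$. All automorphisms and vector fields on $M$ and on its subspaces are required to preserve the projection to $X$. They are therefore described by $N$ component functions. For a closed complex subspace $\Sigma\subset M$ with ideal $I\subset\Olo(M)$, the space $\Olo(\Sigma)=\Olo(M)/I$ has its canonical Fr\'echet topology. A vector field $\xi$ is \emph{tangent} to $\Sigma$ if $\xi(I)\subset I$. Complete always means complete in complex time.

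\begin{definition}[Varolin \cite{Var01}]
A Lie algebra of holomorphic vector fields has the \emph{density property} if its complete members generate a dense subalgebra.
\end{definition}

If a closed Lie algebra $\y$ on $Y$ has this property, so does the algebra $\Olo(X,\y)$ on $M$. Indeed, finite sums of fields $a\xi$ with $a\in\Olo(X)$ and $\xi\in\y$ are dense, $a\xi$ is complete when $\xi$ is, and $a[\xi,\eta]=[a\xi,\eta]$.

\begin{definition}
An \emph{entire isotopy} of $\Sigma$ is a holomorphic automorphism of $\C\times\Sigma$ of the form $(t,w)\mapsto(t,\psi_t(w))$, with $\psi_0=\Id$. Its \emph{generator} is the time-dependent vector field $v_t=(\partial_t\psi_t)\circ\psi_t^{-1}$. A family of entire isotopies parametrized by a compact metric space $\Lambda$ is \emph{continuous} if $\psi$ and $\psi^{-1}$ belong to $C(\Lambda,\Olo(\C\times\Sigma)^N)$.
\end{definition}

For a closed Lie algebra $\g$ on $M$, put $\mathcal V(\g)=C(\Lambda,\Olo(\C,\g))$. This is a Fr\'echet space. Given $V\in\mathcal V(\g)$, let $D_V\subset\Lambda\times\C\times M$ be the open set of points $(\lambda,t,w)$ for which the problem
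\[
 \dot\gamma(s)=t\,V_{\lambda,st}(\gamma(s)),\qquad\gamma(0)=w
\]
has a solution on $[0,1]$. The \emph{flow} of $V$ is the map $\phi^V(\lambda,t,w)=(\lambda,t,\gamma(1))$. It is a homeomorphism of $D_V$ onto an open set, and it is biholomorphic for fixed $\lambda$.

Theorem \ref{exact} is the case of the following proposition in which $X$ and $\Lambda$ are points.

\begin{proposition}\label{main}
Let $\g$ be a closed Lie algebra on $M$ with the density property, consisting of fields tangent to $\Sigma$. Assume that its image $\h$ in $\Olo(\Sigma)^N$ is closed. Let $\psi$ be a continuous family of entire isotopies of $\Sigma$ whose generator $v$ takes values in $\h$. Then $v$ is the restriction of some $V\in\mathcal V(\g)$. For every such $V$, the flow $\phi^V$ is a locally uniform limit on $D_V$ of continuous families $\Phi$ of entire isotopies of $M$, with generators in $\g$, such that $\Phi|_\Sigma=\psi$.
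\end{proposition}

Let $G$ be the set of continuous families of entire isotopies of $M$ with generators in $\g$. Let $H$ be the corresponding set for $\Sigma$ and $\h$. Convergence in $G$ and in $H$ means convergence of the maps and of their inverses.

\begin{lemma}\label{groups}
\begin{itemize}
\item[\rm(i)] $G$ and $H$ are metrizable topological groups, $G$ is completely metrizable, and restriction is a continuous homomorphism $\rho\colon G\to H$. The map $H\to\mathcal V(\h)$ which assigns to an isotopy its generator is continuous.
\item[\rm(ii)] For every $V\in\mathcal V(\g)$ there are $\Phi_j\in G$ such that $\Phi_j\to\phi^V$ locally uniformly on $D_V$, and $\Phi_j^{-1}\to(\phi^V)^{-1}$ locally uniformly on $\phi^V(D_V)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) To compute $\psi\circ\chi$ on $\C\times\Sigma$, extend the components of $\psi$ to $\C\times X\times\C^N$ and those of $\chi$ to $\C\times M$ by Cartan's Theorem B, and substitute. Substitution is continuous and the restriction maps are open. Hence composition is continuous, and so is the generator as a function of $(\psi,\psi^{-1})$.

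Let $\psi\in H$ have generator $v$, and let $\eta\in\Olo(\C,\h)$. Then
\[
 \partial_t(\psi_t^*\eta_t)=\psi_t^*\bigl(\partial_t\eta_t+[v_t,\eta_t]\bigr).
\]
By iteration, all Taylor coefficients of the entire curve $\psi_t^*\eta_t$ at $t=0$ lie in $\h$. As $\h$ is closed, $\psi_t^*\eta_t\in\h$ for all $t$. The generator of $\psi^{-1}$ is $-\psi_t^*v_t$, so $\psi^{-1}\in H$. Consequently $(\psi_t)_*$ preserves $\h$ as well. If $\chi\in H$ has generator $\eta$, then $\psi\circ\chi$ has generator $v_t+(\psi_t)_*\eta_t$. Thus $H$ is a group.

The same argument applies to $G$. The pairs $(\Phi,\Phi^{-1})$ with $\Phi\in G$ form a closed subset of a Fr\'echet space, so $G$ is completely metrizable. If $\Phi\in G$ has generator $V$ and $f\in I$, the Taylor coefficients of $f\circ\Phi_t$ are multiples of $(\partial_t+V)^jf|_{t=0}\in I$. Since $I$ is closed, $\Phi$ preserves $\Sigma$.

(ii) This is the Anders\'en--Lempert construction with parameters. On a compact subset of $D_V$, the flow depends continuously on $V$. By a partition of unity on $\Lambda$ and the density property, we may assume that $V$ is a finite sum of terms $a(\lambda)t^i\eta$, where $\eta$ is an iterated bracket of complete fields in $\g$. For fixed $s$, the field $tV_{\lambda,st}$ is then a Lie combination of fields $b(\lambda,t)\xi$, where $\xi\in\g$ is complete and $b$ is polynomial in $t$.

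Subdivide $[0,1]$, freeze $s$ on each piece, and replace sums and brackets by compositions and commutators of flows. By \cite[Theorem 4.8.2 and Corollary 4.8.4]{Book}, this approximates $\phi^V$ by finite compositions $\Theta_{\lambda,t}$ of maps $\exp(b(\lambda,t)\xi)$. The estimates involve only bounds for the fields on compact sets, so they are locally uniform in $(\lambda,t,x)$. Put $\Phi_{\lambda,t}=\Theta_{\lambda,t}\circ\Theta_{\lambda,0}^{-1}$. This does not affect the approximation, because $\phi^V$ is defined and equal to the identity on $\Lambda\times\{0\}\times M$. By the proof of (i), the flow of a complete field in $\g$ preserves $\g$. Hence the generator of $\Phi$ takes values in $\g$, and $\Phi\in G$. The convergence of the inverses follows from Rouch\'e's theorem.
\end{proof}

We also need a fact about group actions, whose proof is postponed. It is a variant of results in \cite{Pettis,Ancel}.

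\begin{lemma}\label{effros}
Let a completely metrizable topological group $G$ act continuously on a metric space $\E$. Assume that $\overline{Ue}$ is a neighborhood of $e$ for every $e\in\E$ and every neighborhood $U$ of the identity. If $U,U'\subset G$ are open, $e,e'\in\E$, and $U'e'$ meets $\overline{Ue}$, then $U'e'$ meets $Ue$. In particular, all orbits are closed.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{main}]
The map $\g\to\h$ is a surjection of Fr\'echet spaces. So is $\Olo(\C,\g)\to\Olo(\C,\h)$, since $\Olo(\C)$ is nuclear. A surjection of Fr\'echet spaces has a continuous section by the Bartle--Graves--Michael theorem. Therefore $\mathcal V(\g)\to\mathcal V(\h)$ is surjective, and hence open. This proves the first assertion.

Let $\chi\in H$ be arbitrary, and let $W\in\mathcal V(\g)$ be any extension of its generator. The trajectories starting on $\Sigma$ are the curves $s\mapsto\chi_{\lambda,st}(w)$. So $D_W$ contains $\Lambda\times O$ for some open neighborhood $O$ of $\C\times\Sigma$ in $\C\times M$. For each $\lambda$, the restriction $\phi^W|_{\C\times\Sigma}$ and $\chi$ are entire curves in $\Olo(\Sigma)^N$. They have the same derivatives at $t=0$, namely the restrictions of $(\partial_t+W)^jy|_{t=0}$, where $y=(y_1,\dots,y_N)$ are the coordinates. Hence they coincide. Restriction $\Olo(O)\to\Olo(\C\times\Sigma)$ is continuous, and the same reasoning applies to the inverse maps. Thus the sequence given by Lemma \ref{groups}(ii) satisfies
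\begin{equation}\label{eq:conv}
 \Phi_j\to\phi^W\ \text{on } D_W,\qquad\rho(\Phi_j)\to\chi\ \text{in } H.
\end{equation}

Let $U$ be a neighborhood of the identity in $G$. By Rouch\'e's theorem, there are a compact set $L\subset\Lambda\times\C\times M$ and $\varepsilon>0$ such that $U$ contains all $\Phi\in G$ with $|\Phi-\Id|<\varepsilon$ on $L$. For all $W$ in a small neighborhood $\mathcal W$ of $0$ in $\mathcal V(\g)$, we have $L\subset D_W$ and $|\phi^W-\Id|<\varepsilon$ on $L$. The image of $\mathcal W$ is a neighborhood of $0$ in $\mathcal V(\h)$. The elements of $H$ whose generators lie in this image form a neighborhood of the identity, and they belong to $\overline{\rho(U)}$ by \eqref{eq:conv}. By right translation, $\overline{\rho(U)\chi}$ is a neighborhood of $\chi$ for every $\chi\in H$. So Lemma \ref{effros} applies to the left action of $G$ on $H$.

Now let $V$ extend the generator of $\psi$. Fix a compact set $L\subset D_V$ and $\varepsilon>0$, and put
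\[
 U=\{g\in G:|g-\phi^V|<\varepsilon\text{ on }L\}.
\]
By \eqref{eq:conv}, $\psi\in\overline{\rho(U)}$. The sets $g(L)$, $g\in U$, lie in a single compact set $L'$. Let $U'$ consist of all $g'\in G$ with $|(g')^{-1}-\Id|<\varepsilon$ on $L'$. Lemma \ref{effros}, with $e=\Id$ and $e'=\psi$, gives $g\in U$ and $g'\in U'$ such that $\rho(g)=\rho(g')\psi$. Then $\Phi=(g')^{-1}g$ satisfies $\rho(\Phi)=\psi$ and $|\Phi-\phi^V|<2\varepsilon$ on $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oka}]
As in \cite{FL}, write $f=a\circ\sigma$. Here $a$ is the affine part of $f$ at the origin, and $\sigma$ takes values in the subgroup $\mathcal S\subset\mathcal G$ of maps of the form $z+O(|z|^2)$. The affine maps in $\mathcal G$ form a complex Lie group, so Grauert's Oka principle \cite[Theorem 5.4.4]{Book} provides the required homotopy of $a$. It remains to treat $\sigma$.

For $E\in\mathcal S$ put $S_t(E)(z)=t^{-1}E(tz)$. This is an entire isotopy in $\mathcal S$ with $S_1(E)=E$. By the Schwarz lemma,
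\begin{equation}\label{eq:schwarz}
 \sup_{|z|\le R}|S_t(E)(z)-z|\le\sup_{|z|\le R}|E(z)-z|,\qquad|t|\le1 .
\end{equation}
Let $\y$ consist of all holomorphic vector fields on $\C^n$ that vanish to second order at the origin. For the two subgroups we also require them to be divergence free, respectively Hamiltonian. Each homogeneous member of $\y$ is a finite sum of complete members; see \cite{AL,And} and \cite[Proposition 5.2]{F96}. So $\y$ and $\g=\Olo(X,\y)$ have the density property. Take $\Sigma=X_0\times\C^n$. By Cartan's extension theorem for Fr\'echet valued functions, $\h=\Olo(X_0,\y)$, and this space is closed.

The isotopy $\psi_t=S_t(\sigma)$ is holomorphic over $X_0$ and over a Stein neighborhood of $T$. Let $v$ be its generator, and extend $v|_{X_0}$ to $V^0\in\mathcal V(\g)$. Near $T$, the difference $v-V^0$ is a holomorphic function of $x$ with values in the Fr\'echet space $C(\Lambda,\Olo(\C,\y))$, and it vanishes on $X_0$. By the Oka--Weil theorem for the ideal sheaf of $X_0$, it can be approximated on $T$ by global functions vanishing on $X_0$. (The vector valued statements follow from the scalar ones by nuclearity.) We obtain $V\in\mathcal V(\g)$ which equals $v$ over $X_0$ and approximates $v$ over $T$.

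Apply Proposition \ref{main} and set $t=1$. This gives a continuous family of holomorphic maps $F_\lambda\colon X\to\mathcal S$ such that $E=F^{-1}\circ\sigma$ is the identity on $\Lambda\times X_0$ and is as close to the identity as desired on $\Lambda\times T$.

Let $r$ be a retraction of a neighborhood of $\Lambda_0$ onto $\Lambda_0$. Let $\beta\colon\Lambda\to[0,1]$ be continuous, supported in this neighborhood, and equal to $1$ on $\Lambda_0$. Replace $F_\lambda$ by $F_\lambda\circ S_{\beta(\lambda)}(E_{r(\lambda)})$, where the second factor is the identity if $\beta(\lambda)=0$. The new $F$ retains the properties above, by \eqref{eq:schwarz}, and it equals $\sigma$ on $\Lambda_0\times X$. The homotopy
\[
 \sigma^s=F\circ S_{1-s}(F^{-1}\circ\sigma)
\]
then satisfies (i)--(iii).

For the last assertion, take $T=\varnothing$ and let $\Lambda$ be a point. The construction of $F$ uses only $\sigma|_{X_0}$, so this factor always extends. The affine factor extends holomorphically if and only if its linear part extends continuously.
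\end{proof}

\begin{proof}[Proof of Lemma \ref{effros}]
If $O\subset G$ is open, then $\overline{Oe}$ is a neighborhood of each point $ge\in Oe$. This follows by applying the hypothesis to $ge$ and $Og^{-1}$. The same holds for $e'$.

Fix a complete metric on $G$, and start with $U_1=U$ and $U_1'=U'$. Suppose that we have open sets $U_j,U_j'$ and an element $g_j'\in U_j'$ with $g_j'e'\in\overline{U_je}$. Since $\overline{U_j'e'}$ is a neighborhood of $g_j'e'$, there is $g_j\in U_j$ such that
\[
 g_je\in\overline{U_j'e'},\qquad\mathrm{dist}(g_je,g_j'e')<1/j .
\]
Choose an open set $U_{j+1}\ni g_j$ of diameter less than $1/j$ whose closure lies in $U_j$. Since $\overline{U_{j+1}e}$ is a neighborhood of $g_je$, it contains a point $g_{j+1}'e'$ with $g_{j+1}'\in U_j'$. Choose an open set $U_{j+1}'\ni g_{j+1}'$ of diameter less than $1/j$ whose closure lies in $U_j'$, and continue.

By completeness, $g_j\to g\in U$ and $g_j'\to g'\in U'$. By continuity, $ge=g'e'$. Taking $U=U'=G$ shows that orbits are closed.
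\end{proof}

The next two applications use nonreduced subspaces.

\begin{proof}[Proof of Corollary \ref{tangent}]
Let $\y$ be the algebra of all holomorphic vector fields on $Y$. Take $X=\C$ and $\g=\Olo(\C,\y)$, and let $\Sigma\subset X\times Y$ be defined by $x^2=0$. Then $\h=\y\oplus x\y$ is closed. On $\Sigma$, the field $x\xi$ generates the entire isotopy which acts on functions by $f\mapsto f+tx\,\xi(f)$. Extend it by Proposition \ref{main} and set $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jets}]
Differentiating the homotopy in (a) gives (b). Conversely, assume (b).

Kaliman and Kutzschebauch \cite[Theorem 6]{KKcrit} proved that the Lie algebra of polynomial vector fields vanishing on an algebraic set in $\C^n$ is generated by its complete members, provided that the set has codimension at least two and all its Zariski tangent spaces have dimension less than $n$. Hence the algebra $\g$ of fields on $X\times\C^n$ that vanish on $X\times Z$ has the density property. Let $\mathcal J$ be the ideal sheaf of $X\times Z$, and let $\Sigma$ be defined by $\mathcal J^{m+1}$. The fields in $\g$ are tangent to $\Sigma$. By Theorem B, $\h$ is the kernel of $\Olo(\Sigma)^n\to\Olo(X\times Z)^n$, so it is closed.

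Let $A$ be the automorphism of the normal bundle over $X\times Z$ induced by $P$. By (b) and Grauert's Oka principle with interpolation at $t=0,1$, there are holomorphic automorphisms $A_t$ of this bundle, entire in $t$, with $A_0=\Id$ and $A_1=A$. Taking the normal derivative maps $\mathcal J^{\oplus n}$ onto the sheaf of endomorphisms of the normal bundle. By Theorem B, there is a holomorphic map $R\colon\C\times X\times\C^n\to\C^n$ which vanishes on $\C\times X\times Z$ and has normal derivative
\[
 \frac{A_t-(1-t)\Id-tA}{t(1-t)} .
\]
The maps $(1-t)\Id+tP+t(1-t)R_t$ fix $Z$ pointwise and induce $A_t$ on its normal bundle. They are thus locally biholomorphic along $Z$, and they define an entire isotopy $\psi$ of $\Sigma$ with $\psi_1=P|_\Sigma$. Its generator vanishes on $X\times Z$, so it takes values in $\h$. Proposition \ref{main} extends $\psi$ to an entire isotopy $\Phi$, and $F=\Phi_1$ satisfies (a).
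\end{proof}

\section{Algebraic subvarieties}\label{sec:alg}

Let $Z$ be a smooth affine variety of pure dimension $k$, and let $p\colon Z\to\C^k$ be a finite morphism. It is flat, so $\C[Z]$ is a projective, hence free, module over $\C[x_1,\dots,x_k]$. Let $d$ be its rank, and fix a basis. The fibre over $x\in\C^k$ is described by the $d$-dimensional algebra
\[
 A_x=\C[Z]/\mathfrak m_x\C[Z].
\]
Holomorphic maps $h\colon Z\to\C^r$ are the same as holomorphic sections $x\mapsto h(x)\in A_x^r\cong\C^{dr}$. Entire maps act on $A_x^r$ by substitution into their power series.

\begin{definition}
A holomorphic map $h\colon Z\to\C^r$ is a \emph{$p$-embedding} if the proper map $(p,h)\colon Z\to\C^{k+r}$ is an embedding.
\end{definition}

This means that $h$ separates the points of each fibre of $p$ and that $dh$ is injective on $\ker dp$. Equivalently, the components of $h(x)$ generate the unital algebra $A_x$ for every $x$.

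\begin{proposition}\label{lift}
Let $q\ge2$, and let $h_t\colon Z\to\C^q$ be $p$-embeddings depending holomorphically on $t\in\C$. There is an entire isotopy $\Phi$ of $\C^k\times\C^q$, preserving the first projection, such that $\Phi_t\circ(p,h_0)=(p,h_t)$.
\end{proposition}

\begin{proof}
Let $G$ be the group of Section \ref{sec:main} for $X=\C^k$, $Y=\C^q$ and the algebra of all fields tangent to $Y$, with $\Lambda$ a point. Let $\E$ be the space of entire families $e_t$ of $p$-embeddings with $e_0=h_0$, in the compact-open topology. We regard its elements as sections over $B=\C\times\C^k$, and we denote the constant family by $c$. The group $G$ acts continuously on $\E$. We show that the orbit of $c$ is dense and that Lemma \ref{effros} applies. It follows that $Gc=\E$, which is the assertion.

Fix closed balls $T\Subset T'\Subset T''$ in $B$, centered at the origin. For a compact set $K\subset\C^q$ and $\varepsilon>0$, put
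\[
 U(K,\varepsilon)=\{\Phi\in G:|\Phi^{\pm1}-\Id|<\varepsilon\text{ on }T\times K\}.
\]
As $T$, $K$ and $\varepsilon$ vary, these sets form a basis of neighborhoods of the identity.

\emph{Step 1: the constant family.} Let $\Pi$ be the space of polynomial vector fields on $\C^q$ of degree less than $d$. For $e\in\E$, the components of $e_t(x)$ generate $A_x$. So the evaluation
\[
 \mathrm{ev}_e\colon\Pi\to A_x^q,\qquad\xi\mapsto\xi(e_t(x)),
\]
is a surjection of vector bundles over $B$. Choose a holomorphic map $V\colon B\to\Pi$ with $\mathrm{ev}_e(V)=\partial_te$. The flow of $V$ is defined on $\C\times(p,h_0)(Z)$ and takes $c$ to $e$. By Lemma \ref{groups}(ii), there are $\Phi_j\in G$ with $\Phi_jc\to e$ and $\Phi_j^{-1}e\to c$. In particular, $Gc$ is dense.

Let $R$ be a holomorphic right inverse of $\mathrm{ev}_c$. If $|e-c|<\delta$ over $T'$ and $\delta$ is small, then $R(\mathrm{ev}_eR)^{-1}\partial_te$ solves the same equation over the interior of $T'$. By the Cauchy estimates, it is $O(\delta)$ over $T$. By the Oka--Weil theorem for the bundle $\ker\mathrm{ev}_e$, the global solution $V$ can be chosen to be $O(\delta)$ over $T$ as well. Thus for all $K,\varepsilon$ there is $\delta>0$ such that
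\begin{equation}\label{eq:near}
 |e-c|<\delta\text{ over }T'\quad\Longrightarrow\quad
 e\in\overline{U(K,\varepsilon)c}\ \text{ and }\ c\in\overline{U(K,\varepsilon)e}.
\end{equation}

\emph{Step 2: an arbitrary family.} Fix $e\in\E$ and $U=U(K,\varepsilon)$. By \cite{AL}, there are complete fields $\xi_1,\dots,\xi_l$ on $\C^q$ whose span contains $\Pi$. Put
\[
 \Xi(\tau)=\exp(\tau_1\xi_1)\circ\dots\circ\exp(\tau_l\xi_l),\qquad\tau\in\C^l .
\]
For each $x$, the map $\tau\mapsto\Xi(\tau)(h_0(x))\in A_x^q$ is a submersion at $0$. Restrict it to a holomorphic complement of the kernel of its differential, and apply the inverse function theorem. We see that any element of $\E$ which is close enough to $c$ over $T''$ has the form $\Xi(\tau)c$ over the interior of $T''$, where $\tau(t,x)$ is holomorphic and $\tau(0,x)=0$.

By Step 1, we can choose $\Psi\in G$ such that $\Psi^{-1}e$ has this form. Approximate $\tau$ on $T'$ by entire maps $\tau^j$ vanishing at $t=0$, and put $\Psi_j=\Psi\circ\Xi(\tau^j)\in G$. The maps $\Psi_j^{\pm1}$ converge uniformly on compact subsets of $T'\times\C^q$, and $e^j=\Psi_j^{-1}e$ tends to $c$ over $T'$. By equicontinuity, there is $U'=U(K',\varepsilon')$ such that
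\[
 \Psi_jU'U'\Psi_j^{-1}\subset U\quad\text{for all }j .
\]
Take $\delta$ as in \eqref{eq:near} for $U'$. Let $\mathcal N\subset\E$ be the open set of families which are $\delta$-close to $c$ over $T'$, and choose $j$ with $e^j\in\mathcal N$. Then $\mathcal N\subset\overline{U'c}\subset\overline{U'U'e^j}$. Hence the neighborhood $\Psi_j\mathcal N$ of $e$ is contained in $\overline{Ue}$, as required.
\end{proof}

To use Proposition \ref{lift} we must find deformations of $p$-embeddings. This is where the dimension condition enters.

\begin{definition}\label{generic}
Let $\nu\in\{0,1\}$. A finite morphism $\pi\colon Z\to\C^{k+\nu}$ is \emph{generic} if
\begin{itemize}
\item[\rm(a)] for each $\kappa\ge1$, the set where $\dim\ker d\pi\ge\kappa$ has dimension at most $k-\kappa(\kappa+\nu)$;
\item[\rm(b)] the set of pairs of distinct points with the same image has dimension at most $k-\nu$, and the set of such triples has dimension at most $k-2\nu$.
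\end{itemize}
A set of negative dimension is understood to be empty.
\end{definition}

\begin{proposition}\label{sections}
Let $q\ge2$ and $k\le2q-2$, and let $p\colon Z\to\C^k$ be finite.
\begin{itemize}
\item[\rm(i)] If $p$ is generic and $h_0,h_1\colon Z\to\C^q$ are $p$-embeddings, then an automorphism of $\C^{k+q}$ takes $(p,h_0)$ to $(p,h_1)$.
\item[\rm(ii)] If $u\in\C[Z]$ and $(p,u)$ is generic, there is a holomorphic map $h\colon Z\to\C^{q-1}$ such that $(p,u,h)$ is an embedding.
\end{itemize}
\end{proposition}

The topological input is the following lemma, proved at the end of the section.

\begin{lemma}\label{top}
Let $\Omega\subset\C^m\times\C^l$ be Zariski open. Let $\delta(x)$ be the codimension of $\C^l\setminus\Omega_x$, with $\delta(x)=\infty$ if this set is empty. Assume that $\dim\{\delta\le j\}\le2j-1$ for all $j\ge0$. Then every continuous section of $\Omega\to\C^m$ over a closed algebraic subset, possibly empty, extends to a continuous section over $\C^m$.
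\end{lemma}

\begin{proof}[Proof of Proposition \ref{sections}]
In case (i), put $\nu=0$, $u=0$ and $\pi=p$. In case (ii), put $\nu=1$ and $\pi=(p,u)$. Let $r=q-\nu$, and consider the Zariski open set
\[
 \Omega=\{(x,c):c\in A_x^r,\ \text{the elements }u(x),c_1,\dots,c_r\text{ generate }A_x\}.
\]
Its holomorphic sections are the maps $h\colon Z\to\C^r$ for which $(\pi,h)$ is an embedding.

The complement of $\Omega_x$ has two kinds of pieces. Each pair of distinct points of $p^{-1}(x)$ with the same image under $\pi$ gives a linear subspace of codimension $r$. Each point of $p^{-1}(x)$ with $\dim\ker d\pi=\kappa\ge1$ gives the set of those $c$ whose differential is not injective on this kernel. It has codimension $\max\{r-\kappa+1,0\}$. Let $\kappa(x)$ be the largest dimension of $\ker d\pi$ on $p^{-1}(x)$, and recall that $k\le2r+2\nu-2$.

The points with $\kappa(x)\le1$ and $\delta(x)<\infty$ satisfy $\delta(x)=r$. They form a set of dimension at most $k-\nu\le2r-2+\nu$. The points with $\kappa(x)=\kappa\ge2$ satisfy $\delta(x)\ge r-\kappa+1$. They form a set of dimension at most
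\[
 k-\kappa(\kappa+\nu)\le2(r-\kappa+1)-2+\nu .
\]
Therefore
\begin{equation}\label{eq:dim}
 \dim\{\delta\le j\}\le2j-2+\nu,\qquad j\ge0 .
\end{equation}

We now check the hypothesis of Theorem \ref{gromov}. Let $\xi$ be a complete polynomial field on $\C^r$, and let $i\ge0$. The automorphisms $(\omega,w)\mapsto(\omega,\exp(s\omega^i\xi)(w))$ of $\C^{1+r}$, applied to $(u(x),c)$, do not change the subalgebra that this tuple generates. So $u(x)^i\xi(c)$ is a complete vector field on $\Omega$, tangent to the fibres. If $r\ge2$, every polynomial field on $\C^r$ is a sum of complete polynomial fields. Since $A_x$ is spanned by the monomials of degree less than $d$ in $(u(x),c)$, finitely many of our fields span $A_x^r$ at every point of $\Omega$.

If $r=1$, we are in case (ii) with $q=2$ and $k\le2$. By genericity, $\pi$ has finitely many critical points and triple points. Let $B_0\subset\C^k$ be their image under $p$. Over $x\notin B_0$, the fibres of $\pi$ have length at most two. For $c\in\Omega_x$, Nakayama's lemma then gives $A_x=\C[u(x)]+\C[u(x)]c$. So the fields obtained from $\partial/\partial w$ and $w\,\partial/\partial w$ span over $\C^k\setminus B_0$. For $r\ge2$ we put $B_0=\varnothing$.

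In case (ii), Lemma \ref{top} and \eqref{eq:dim} give a continuous section of $\Omega$. As $\Omega$ is open, we can make it locally constant near the finite set $B_0$. Theorem \ref{gromov} provides a holomorphic section.

In case (i), \eqref{eq:dim} shows that Lemma \ref{top} applies to $\C\times\Omega\to\C\times\C^k$. We obtain a continuous section which equals $h_0$ at $t=0$ and $h_1$ at $t=1$. After a continuous reparametrization, it is independent of $t$ near these two values. Theorem \ref{gromov} gives an entire family of $p$-embeddings joining $h_0$ to $h_1$. Proposition \ref{lift} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extend}]
Put $q=n-k$, so that $q\ge2$ and $k\le2q-2$. We show that any two closed algebraic embeddings $f,g\colon Z\to\C^n$ differ by a holomorphic automorphism of $\C^n$. We call such embeddings equivalent.

Let $L\subset\C[Z]$ consist of the restrictions of polynomials of degree at most two under one fixed closed embedding of $Z$. Choose $u_1,\dots,u_k\in L$, and let $\ell_1,\dots,\ell_k$ be affine functions of $f$. Put
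\[
 p^j=(u_1,\dots,u_j,\ell_{j+1},\dots,\ell_k),\qquad0\le j\le k .
\]
We claim that for almost every choice, the maps $p^j$ and, for $j<k$, the maps $(p^j,u_{j+1})$ are finite and generic.

The two linear systems define closed affine embeddings of $Z$. Take the closure of $Z$ in the product of the corresponding projective spaces. Its boundary has dimension at most $k-1$ and lies over both hyperplanes at infinity. Each component of $p^j$ defines a hyperplane in one of the two factors, and $k$ general such hyperplanes have no common point on the boundary. So at each boundary point some component of $p^j$ tends to infinity. Hence $p^j$ is proper, and therefore finite.

The differentials of the members of either system span every cotangent space of $Z$. The $(k+\nu)\times k$ matrices whose kernel has dimension at least $\kappa$ have codimension $\kappa(\kappa+\nu)$. Counting the dimension of the incidence variety gives condition (a) of Definition \ref{generic}. Pairs and triples of points in the fibres of a finite map $p^j$ form sets of dimension at most $k$. The members of $L$ take arbitrary values at any three distinct points. So a general $u_{j+1}$ identifies only a set of pairs of dimension at most $k-1$, and a set of triples of dimension at most $k-2$. This gives (b) and proves the claim.

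After an affine change of coordinates, $f$ has the form $(p^0,h)$. By Proposition \ref{sections}(i), all embeddings of the form $(p^j,h)$ with fixed $j$ are equivalent. By part (ii), there is an embedding $(p^j,u_{j+1},h')$ for each $j<k$. A permutation of the coordinates turns it into $(p^{j+1},\ell_{j+1},h')$. It follows that $f$ is equivalent to an embedding of the form $(u_1,\dots,u_k,h)$. By Fubini's theorem, the same $u_1,\dots,u_k$ can be used for $g$. One more application of Proposition \ref{sections}(i) shows that $f$ and $g$ are equivalent.

We turn to jets. The condition on $P'$ is necessary because $\C^n$ is contractible. For the converse, compose $P$ with the inverse of an automorphism extending $\varphi$. Then $P|_Z=\Id$, and $P'|_Z$ is still homotopic to the identity matrix. Restricting this homotopy to $TZ$ gives a loop of bundle monomorphisms $TZ\to Z\times\C^n$, based at the inclusion. The space of injective linear maps $\C^k\to\C^n$ is $2q$-connected, $Z$ has the homotopy type of a complex of dimension at most $k$, and $k+1\le2q$. So the loop is contractible. By homotopy lifting, $P'|_Z$ is homotopic to the identity through maps which are the identity on $TZ$. Hence it induces an automorphism of the normal bundle which is homotopic to the identity, and Theorem \ref{jets} applies.
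\end{proof}

\begin{proof}[Proof of Lemma \ref{top}]
A morphism of complex algebraic varieties is a topological fibre bundle over a dense Zariski open subset of the target \cite[Corollaire 5.1]{Ver}. By Noetherian induction, it suffices to extend a section from $\overline S\setminus S$ to $\overline S$, where $S\subset\C^m$ is a smooth irreducible locally closed set over which $\delta$ is constant and $\Omega$ is a topological fibre bundle. The case $\delta=\infty$ is Tietze's theorem. Otherwise the fibre $F$ is $(2\delta-2)$-connected and $\dim S\le2\delta-1$.

By Tietze's theorem and the openness of $\Omega$, the section extends to a neighborhood of $\overline S\setminus S$ in $\overline S$. Triangulate the pair, and choose a closed regular neighborhood $N$ of $\overline S\setminus S$ on which the section is defined.

If $\delta=1$, then $F$ is connected, and $\overline S\setminus\operatorname{int}N$ is a point or a connected noncompact surface. Such a surface deformation retracts onto a graph containing its boundary, so the section extends.

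If $\delta\ge2$, then $F$ is simply connected and has finitely generated homotopy groups. They form local systems $\pi_i$ on $S$. Let $\iota\colon S\to\overline S$ be the inclusion. The obstructions to extending the section lie in the groups
\[
 H^{i+1}(\overline S\setminus\operatorname{int}N,\partial N;\pi_i)\cong H^{i+1}(\overline S,\iota_!\pi_i).
\]
For $i\le2\delta-2$ the coefficients vanish. For $i\ge2\delta-1$ we have $i+1>\dim\overline S$. These groups vanish by Artin's theorem: the cohomology of a constructible sheaf on an affine variety is zero above the dimension of the variety \cite[Theorem 3.1.13]{Laz}.
\end{proof}

\section{Possible generalizations}\label{sec:gen}

Ugolini's proof relies on the factorization theorem of Ivarsson and Kutzschebauch \cite{IK}. To extend it to other Lie algebras, he proposed the following \emph{generalized Vaserstein problem} \cite[Section 3]{Ugo}. Let $\g$ be a Lie algebra of vector fields with the density property, and let $F$ be a nullhomotopic holomorphic map from a Stein manifold to the $\g$-orbit of a point $y_0$. Can one write
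\begin{equation}\label{eq:gvp}
 F(\zeta)=\exp(f_l(\zeta)\xi_l)\circ\dots\circ\exp(f_1(\zeta)\xi_1)(y_0)
\end{equation}
with complete fields $\xi_j\in\g$ and holomorphic functions $f_j$?

Let $Y=\{(x,y,z)\in\C^3:xy=z^6-1\}$. The Lie algebra of all algebraic vector fields on $Y$ is generated by its complete members \cite{KKhyp}, and $Y$ is its only orbit. The next theorem therefore answers the question in the negative.

\begin{theorem}\label{gvp}
The curve $F\colon\C\to Y$, $F(\zeta)=(\zeta^3-1,\zeta^3+1,\zeta)$, has no representation \eqref{eq:gvp} with entire functions $f_j$ and complete algebraic vector fields $\xi_j$.
\end{theorem}

\begin{proof}
Call two entire curves $(x,y,z)$ and $(x',y',z')$ in $Y$ \emph{$x$-related} if $x'$ is the product of $x$ with a nowhere vanishing entire function and $z'-z\in x\,\Olo(\C)$. Define \emph{$y$-related} in the same way. Both are equivalence relations. Let $\mathcal C$ be the set of curves which can be joined to a constant curve by a finite chain of related curves.

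By Makar-Limanov \cite{ML}, the algebraic automorphisms of $Y$ are generated by the maps $(x,y,z)\mapsto(\mu x,\mu^{-1}y,z)$, the maps which fix $x$ and send $z$ to $z+xR(x)$ with $R$ a polynomial, the exchange of $x$ and $y$, and the multiplication of $z$ by sixth roots of unity. The first two kinds take a curve to an $x$-related one. The last two take chains to chains. So all algebraic automorphisms preserve $\mathcal C$.

By Leuenberger's classification \cite[Main Theorem]{Leu}, every complete algebraic vector field on $Y$ is conjugate by an algebraic automorphism to a field of the form
\[
 \xi=a\,(x\partial_x-y\partial_y)+b\,(x\partial_z+6z^5\partial_y),\qquad a,b\in\C[Y].
\]
(His exceptional case occurs only in degree four. The coefficient $b$, which he writes as a rational function, is regular because the second field has no zeros.) Thus $\xi(x)=ax$ and $\xi(z)=bx$. Integrating these equations shows that $\exp(f(\zeta)\xi)(\gamma(\zeta))$ is $x$-related to $\gamma$ for every entire curve $\gamma$ and every $f\in\Olo(\C)$. Hence every curve of the form \eqref{eq:gvp} belongs to $\mathcal C$.

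Suppose that $F\in\mathcal C$. Take a shortest chain $\gamma_i=(x_i,y_i,z_i)$, $0\le i\le N$, with $\gamma_N=F$ and $z_0$ constant. Then $N\ge1$, the functions $z_1,\dots,z_N$ are nonconstant, and the two relations alternate. Also $z_i\ne z_{i-1}$ for every $i$. Otherwise $i\ge2$, the curves $\gamma_{i-1}$ and $\gamma_i$ are related in both ways, and $\gamma_{i-1}$ can be omitted. Consequently, for $0<i<N$,
\begin{equation}\label{eq:div}
 z_i^6-1=x_iy_i\quad\text{divides}\quad(z_i-z_{i-1})(z_{i+1}-z_i)\not\equiv0 .
\end{equation}

Assume that $N\ge2$. Let $T_i(r)$ be the Nevanlinna characteristic of $z_i$, and let $T=T_1+\dots+T_{N-1}$. The second main theorem for the sixth roots of unity and $\infty$, together with \eqref{eq:div}, gives
\[
 5T_i\le T_{i-1}+2T_i+T_{i+1}+O(\log r+\log T)
\]
outside a set of finite measure. Summing over $0<i<N$, we find $T=O(\log r+\log T)$ outside such a set. So all $z_i$ are polynomials. Let $D\ge1$ be the largest degree among $z_1,\dots,z_{N-1}$. As $z_0$ and $z_N$ have degree at most one, \eqref{eq:div} gives $6D\le2D$, a contradiction.

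Hence $N=1$. But then $\zeta-z_0$ is divisible by $\zeta^3-1$ or by $\zeta^3+1$, which is impossible.
\end{proof}

The Lie algebra in this example is not closed. We do not know whether \eqref{eq:gvp} can always be achieved when all complete holomorphic fields on a Stein manifold with the density property are allowed.

Next we show that the codimension in Theorem \ref{extend} has to grow linearly with $k$. For $r\ge2$, let
\[
 Q=\Bigl\{(a,b)\in\C^r\times\C^r:\sum a_ib_i=1\Bigr\},
\]
which is homotopy equivalent to $S^{2r-1}$. By Suslin \cite{Sus}, there is a morphism $A\colon Q\to SL_r(\C)$ with first row $(a_1,a_2,a_3^2,\dots,a_r^{r-1})$. This row has degree $(r-1)!$ as a map to $\C^r\setminus\{0\}$, so $A$ has a nonzero class in $K^{-1}(Q)\cong\mathbb Z$. Embed $Z=Q\times\C^r\subset\C^{3r}$ linearly in $\C^{4r-2}$. Its normal bundle is trivial, of rank $r-1$.

Suppose that the automorphism $(a,b,w)\mapsto(a,b,A(a,b)w)$ of $Z$ extends to an automorphism of $\C^{4r-2}$. The differential of the extension along $Q\times\{0\}$ is nullhomotopic. This gives $[A]+[A^\perp]=0$ in $K^{-1}(Q)$, where $A^\perp\colon Q\to GL_{r-1}(\C)$ is the action on the normal bundle. But $\pi_{2r-1}(GL_{r-1}(\C))$ is finite, so $[A^\perp]=0$, a contradiction. Thus the extension statement fails for $k=3r-1$ and $n=(4k-2)/3$. We have not determined the optimal bound between this value and $3k/2+1$.

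Finally, Theorem \ref{oka} does not carry over to the classification of bundles, since there are $\C^2$-bundles over $\C$ which are not Stein \cite{Dem}. This might be the only obstruction.

\begin{question}
Let $E$ be a holomorphic fibre bundle with fibre $\C^n$ over a Stein manifold. If $E$ is Stein, is it isomorphic to a vector bundle?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ancel} F.~D. Ancel. An alternative proof and applications of a theorem of E.~G. Effros. {\em Michigan Math. J.}, 34:39--55, 1987.

\bibitem{And} E.~Anders\'en. Volume-preserving automorphisms of $\C^n$. {\em Complex Variables Theory Appl.}, 14:223--235, 1990.

\bibitem{AL} E.~Anders\'en and L.~Lempert. On the group of holomorphic automorphisms of $\C^n$. {\em Invent. Math.}, 110:371--388, 1992.

\bibitem{BF} G.~T. Buzzard and F.~Forstneri\v c. An interpolation theorem for holomorphic automorphisms of $\C^n$. {\em J. Geom. Anal.}, 10:101--108, 2000.

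\bibitem{Dem} J.-P. Demailly. Un exemple de fibr\'e holomorphe non de Stein \`a fibre $\C^2$ ayant pour base le disque ou le plan. {\em Invent. Math.}, 48:293--302, 1978.

\bibitem{EG} Y.~Eliashberg and M.~Gromov. Embeddings of Stein manifolds of dimension $n$ into the affine space of dimension $3n/2+1$. {\em Ann. of Math. (2)}, 136:123--135, 1992.

\bibitem{FS} P.~Feller and I.~Stampfli. Holomorphically equivalent algebraic embeddings. arXiv:1409.7319.

\bibitem{F96} F.~Forstneri\v c. Actions of $(\mathbb R,+)$ and $(\C,+)$ on complex manifolds. {\em Math. Z.}, 223:123--153, 1996.

\bibitem{F99} F.~Forstneri\v c. Interpolation by holomorphic automorphisms and embeddings in $\C^n$. {\em J. Geom. Anal.}, 9:93--117, 1999.

\bibitem{Book} F.~Forstneri\v c. {\em Stein manifolds and holomorphic mappings}. Springer, Heidelberg, 2011.

\bibitem{FL} F.~Forstneri\v c and F.~L\'arusson. Oka properties of groups of holomorphic and algebraic automorphisms of complex affine space. {\em Math. Res. Lett.}, 21:1047--1067, 2014.

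\bibitem{FP} F.~Forstneri\v c and J.~Prezelj. Extending holomorphic sections from complex subvarieties. {\em Math. Z.}, 236:43--68, 2001.

\bibitem{FR} F.~Forstneri\v c and J.-P. Rosay. Approximation of biholomorphic mappings by automorphisms of $\C^n$. {\em Invent. Math.}, 112:323--349, 1993.

\bibitem{IK} B.~Ivarsson and F.~Kutzschebauch. Holomorphic factorization of mappings into $SL_n(\C)$. {\em Ann. of Math. (2)}, 175:45--69, 2012.

\bibitem{Kal91} S.~Kaliman. Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$. {\em Proc. Amer. Math. Soc.}, 113:325--334, 1991.

\bibitem{Kal15} S.~Kaliman. Analytic extensions of algebraic isomorphisms. {\em Proc. Amer. Math. Soc.}, 143:4571--4581, 2015.

\bibitem{KKcrit} S.~Kaliman and F.~Kutzschebauch. Criteria for the density property of complex manifolds. {\em Invent. Math.}, 172:71--87, 2008.

\bibitem{KKhyp} S.~Kaliman and F.~Kutzschebauch. Density property for hypersurfaces $UV=P(\overline X)$. {\em Math. Z.}, 258:115--131, 2008.

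\bibitem{KU} S.~Kaliman and D.~Udumyan. On automorphisms of flexible varieties. arXiv:2008.02221.

\bibitem{KLL} F.~Kutzschebauch, M.~Leuenberger, and A.~Liendo. The algebraic density property for affine toric varieties. {\em J. Pure Appl. Algebra}, 219:3685--3700, 2015.

\bibitem{KRP} F.~Kutzschebauch and A.~Ramos-Peon. An Oka principle for a parametric infinite transitivity property. {\em J. Geom. Anal.}, 27:2018--2043, 2017.

\bibitem{Laz} R.~Lazarsfeld. {\em Positivity in algebraic geometry I}. Springer, Berlin, 2004.

\bibitem{Leu} M.~Leuenberger. Complete algebraic vector fields on Danielewski surfaces. {\em Ann. Inst. Fourier}, 66:433--454, 2016.

\bibitem{ML} L.~Makar-Limanov. On groups of automorphisms of a class of surfaces. {\em Israel J. Math.}, 69:250--256, 1990.

\bibitem{Pettis} B.~J. Pettis. On continuity and openness of homomorphisms in topological groups. {\em Ann. of Math. (2)}, 52:293--308, 1950.

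\bibitem{RPU} A.~Ramos-Peon and R.~Ugolini. Parametric jet interpolation for Stein manifolds with the density property. arXiv:1901.02289.

\bibitem{RR} J.-P. Rosay and W.~Rudin. Holomorphic maps from $\C^n$ to $\C^n$. {\em Trans. Amer. Math. Soc.}, 310:47--86, 1988.

\bibitem{Sch} J.~Sch\"urmann. Embeddings of Stein spaces into affine spaces of minimal dimension. {\em Math. Ann.}, 307:381--399, 1997.

\bibitem{Sri} V.~Srinivas. On the embedding dimension of an affine variety. {\em Math. Ann.}, 289:125--132, 1991.

\bibitem{Sus} A.~A. Suslin. On stably free modules. {\em Mat. Sb.}, 102:537--550, 1977.

\bibitem{Ugo} R.~Ugolini. A parametric jet-interpolation theorem for holomorphic automorphisms of $\C^n$. arXiv:1606.04312.

\bibitem{Var00} D.~Varolin. The density property for complex manifolds and geometric structures II. {\em Internat. J. Math.}, 11:837--847, 2000.

\bibitem{Var01} D.~Varolin. The density property for complex manifolds and geometric structures. {\em J. Geom. Anal.}, 11:135--160, 2001.

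\bibitem{Ver} J.-L. Verdier. Stratifications de Whitney et th\'eor\`eme de Bertini--Sard. {\em Invent. Math.}, 36:295--312, 1976.

\end{thebibliography}

\end{document}
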